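\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\de}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title{Major and minor peaks in the Deffuant--Weisbuch model:\\ the sharp form of the $1/2d$ rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Deffuant--Weisbuch model, random pairs of agents adopt their average opinion whenever they disagree by at most $d$. Simulations have long suggested that uniformly distributed opinions end up in about $1/2d$ large clusters, with very small clusters in between. We determine the final state of $N$ agents in the limit $Nd\to\infty$, $d\log N\to0$. Locally it is an equally spaced array in which major and minor clusters alternate, and there are $(0.4441\ldots+o(1))/d$ clusters of each kind. For opinions on a circle we also find the exact number of clusters when $d$ is small and fixed and $N\to\infty$.
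\end{abstract}

\section{Introduction}

The purpose of this paper is to describe the final state of the bounded confidence model of Deffuant, Neau, Amblard and Weisbuch \cite{DNAW}. There are $N$ agents, whose initial opinions are independent and uniform in $[0,1]$. At each step a pair of agents is drawn uniformly at random, and their opinions are updated according to
\begin{equation}\label{rule}
(x,y)\longmapsto\Bigl(\frac{x+y}2,\frac{x+y}2\Bigr)\qquad\text{if }|x-y|\le d .
\end{equation}
If $|x-y|>d$ nothing happens. The opinions converge to finitely many clusters, and the basic question is how many.

The simulations in \cite{DNAW} gave about $1/2d$ clusters. This is known as the \emph{$1/2d$ rule} \cite{W,CFL}; the corresponding statement for Krause's synchronous model is called the $2R$ conjecture \cite{BHT}. By numerical integration of the kinetic equation, Ben-Naim, Krapivsky and Redner \cite{BKR} found that these \emph{major} clusters alternate with tiny \emph{minor} ones. Formal predictions for the spacing have been derived from the linearization at the uniform state \cite{BS,DFBGO,PTH}. On the rigorous side, G\'omez-Serrano, Graham and Le Boudec \cite{GGL} proved convergence to at most $\lceil1/d\rceil$ clusters, gave conditions for consensus, and justified the kinetic equation on bounded time intervals. They also pointed out the difficulty of relating this equation to the final state of the $N$ agents. We are not aware of any earlier proof that the number of clusters is even of order $1/d$ when $Nd\to\infty$, or that minor clusters appear between the major ones.

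Our main result (Theorem~\ref{thm:main}) answers these questions when
\begin{equation}\label{regime}
Nd\to\infty,\qquad d\log N\to0,
\end{equation}
for instance when $d=N^{-\theta}$ with any $\theta\in(0,1)$. Let $\lambda=2.2514\ldots$ be the most unstable wavelength of the uniform state, computed in \cite{BS}. We prove that, near any point away from the boundary, the final clusters are with high probability at distance about $\lambda d/2$ from each other. They contain alternately about $(1-w)\lambda Nd$ and $w\lambda Nd$ agents, where $w\in(0,0.083)$ is a universal constant. In particular
\begin{equation}\label{count}
d\cdot\#\{\text{major clusters}\}\to\frac1\lambda=0.4441\ldots,\qquad
d\cdot\#\{\text{all clusters}\}\to\frac2\lambda=0.8883\ldots
\end{equation}
in probability. The $1/2d$ rule thus has the right order, but its constant has to be corrected, whether or not the minor clusters are counted.

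The central idea comes from the work of Bonacini, Niethammer and Vel\'azquez \cite{BNV} on coagulation-fragmentation equations with kernels near the diagonal. In logarithmic variables, the coagulation of two similar particles is approximately the midpoint rule followed by a shift. It is shown in \cite{BNV} that a support made of well separated peaks is preserved, and that the peaks become Dirac masses because each merger halves the variance. Two new difficulties arise for \eqref{rule}. First, the initial state is far from any array of peaks. We show that a truncated variance is a Lyapunov functional in a large explicit region, and that the instability of the uniform state leads into this region. Second, the gaps between the peaks are not empty, and an agent in a gap drags further agents out of the peaks. We prove that the resulting branching process is subcritical.

The selection of a wavelength by fluctuations was studied for related particle systems in \cite{GPY,BPA}. Our division into a linear, a nonlinear and a clustering phase is the one used in \cite{BPA}, where the convergence of the unstable orbit to the expected clusters is a hypothesis. The local stability of a single Dirac mass for a midpoint model was proved in \cite{DFR}.

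We treat only the midpoint rule, and not partial compromises. We also leave open the case of the interval when $d\log N$ does not tend to zero. In that case fronts coming from the endpoints invade a positive fraction of the interval, and they are expected to select a different period, close to $2.15d$ \cite{BKR,BS}. On a circle there are no such fronts, and we can keep $d$ fixed (Theorem~\ref{thm:circle}).

\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sect:setting} contains the notation and the statements. Section~\ref{sect:strategy} explains the strategy and collects the estimates that link the agents to the kinetic equation. In Section~\ref{sect:peaks} we construct a periodic solution that aggregates in peaks, and in Section~\ref{sect:linear} we show that the fluctuations select it. The proofs are completed in Section~\ref{sect:proof}. An explicit computation is postponed to Appendix~\ref{sect:appendix}.

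\section{Setting and main result}\label{sect:setting}

\subsection{Rescaled variables}

We measure opinions in units of $d$ and set
\[
L:=1/d,\qquad n:=Nd,\qquad T:=\log n .
\]
The opinions $x_i$ now lie in $[0,L]$, the threshold is $1$, and \eqref{regime} is equivalent to $n\to\infty$, $L/T\to\infty$. We select each unordered pair at the times of an independent Poisson clock of rate $1/n$, which does not change the final state. Let
\[
\mu_t:=\frac1n\sum_i\delta_{x_i(t)} .
\]
By \cite[Section~3]{GGL}, for every initial configuration $\mu_t$ converges weakly, almost surely, to a finite sum $\mu_\infty$ of Dirac masses at mutual distances at least $1$. These atoms are the \emph{clusters}. We call a cluster \emph{major} if its mass exceeds $1$, and \emph{minor} otherwise.

We will also use the same process on a circle $\T_\ell=\R/\ell\Z$ with $\ell\ge10$, where midpoints are taken along the short arc. The letters $C,c$ denote positive constants independent of $n$ and $L$, and $A\asymp B$ means $cB\le A\le CB$. ``With high probability'' means with probability tending to $1$.

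\subsection{Weak formulation}

Set $\Delta\vphi(x,y):=\vphi(\frac{x+y}2)-\frac12\vphi(x)-\frac12\vphi(y)$ and
\[
\langle Q(g,h),\vphi\rangle:=\iint_{|x-y|\le1}\Delta\vphi(x,y)\,g(\mathrm dx)h(\mathrm dy).
\]
Then
\begin{equation}\label{weak}
\mu_t=\mu_0+\int_0^tQ(\mu_s,\mu_s)\de s+m_t .
\end{equation}
Here, for real bounded $\vphi$, the process $\langle m_t,\vphi\rangle$ is a martingale with jumps at most $4\|\vphi\|_\infty/n$ and predictable bracket
\begin{equation}\label{bracket}
\frac2n\int_0^t\iint_{|x-y|\le1}|\Delta\vphi|^2\,\mu_s(\mathrm dx)\mu_s(\mathrm dy)\de s .
\end{equation}
Without the martingale we obtain the kinetic equation
\begin{equation}\label{kinetic}
\partial_tf(x)=Q(f,f)(x)=2\int_{-1/2}^{1/2}f(x+s)f(x-s)\de s-f(x)\int_{-1}^1f(x+s)\de s .
\end{equation}
On $\T_\ell$ we write $\hat g(\xi)=\int e^{-i\xi x}g(\mathrm dx)$ for $\xi\in\frac{2\pi}\ell\Z$. With $\sinc x=\sin x/x$ we have
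\begin{equation}\label{fourier}
\widehat{Q(g,h)}(\xi)=\frac1\ell\sum_{\eta+\zeta=\xi}\Bigl(2\sinc\frac{\eta-\zeta}2-\sinc\eta-\sinc\zeta\Bigr)\hat g(\eta)\hat h(\zeta).
\end{equation}

\subsection{Stationary solutions}

The constant $1$ solves \eqref{kinetic}. The linearization $2Q(1,\cdot)$ is the Fourier multiplier
\[
\sigma(\xi)=\frac{8\sin(\xi/2)-2\sin\xi}{\xi}-2 .
\]
We have $\sigma\le\frac12$ for $\xi\ge4$, and $(\xi^2\sigma')'=2\xi\sin\frac\xi2\,(2\cos\frac\xi2-1)$ changes sign only once in $(0,4)$. It follows that $\sigma$ has a unique maximum point $k$ in $(0,\infty)$, and that $\sigma''(k)<0$. Rounded to the last digit,
\[
k=2.79071,\quad \sigma_*:=\sigma(k)=0.57631,\quad \lambda:=\frac{2\pi}k=2.25147,\quad p:=\frac\lambda2=1.12573 .
\]
We also set $q:=p-1$. Since $p>1$, for every $w\in[0,1]$ the array of peaks
\[
\Sigma_w:=\sum_{j\in\Z}\bar m_j\delta_{jp},\qquad
\bar m_j:=\begin{cases}(1-w)\lambda&j\text{ even},\\ w\lambda&j\text{ odd},\end{cases}
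\]
is stationary. Its stability is governed by the number
\begin{equation}\label{kappa}
\kappa(w):=(\alpha+\alpha^2)(\beta+\beta^2),\qquad \alpha:=2(1-w),\quad\beta:=2w .
\end{equation}
As $\kappa=\alpha\beta(3+\alpha\beta)$, this function increases on $[0,\frac12]$. It equals $1$ at
\[
w_c:=\tfrac12\Bigl(1-\sqrt{(5-\sqrt{13})/2}\Bigr)\approx0.0825 .
\]

\subsection{Main result}

\begin{theorem}[Final state on the interval]\label{thm:main}
There is a constant $w\in(0,w_c)$ with the following property. Assume that $n\to\infty$ and $L/T\to\infty$, and let $z\in[0,L]$ satisfy $\min\{z,L-z\}/T\to\infty$. Then there is a random shift $\rho\in[0,\lambda)$ such that, for every $J\in\N$ and $\e>0$, with high probability the restriction of $\mu_\infty$ to $\{|x-z-\rho|\le(J+\frac12)p\}$ has the form
\begin{equation}\label{final}
\sum_{|j|\le J}M_j\delta_{y_j},\qquad |y_j-z-\rho-jp|\le\e,\qquad|M_j-\bar m_j|\le\e .
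\end{equation}
Moreover, \eqref{count} holds in probability.
\end{theorem}

\begin{theorem}[Final state on the circle]\label{thm:circle}
There is $L_0$ with the following property. Fix $L\ge L_0$ such that $\sigma$ has a unique maximum point $2\pi j_*/L$ in $\frac{2\pi}L\N$, and let the initial opinions be independent and uniform on $\T_L$. Then, with high probability as $N\to\infty$, there are exactly $2j_*$ clusters. They are asymptotically equally spaced, and alternately major and minor.
\end{theorem}

For large $L$ the maximum is attained at one of the two lattice points adjacent to $k$. The uniqueness assumption therefore excludes only a discrete set of values of $L$.

\section{Strategy of the proof and auxiliary results}\label{sect:strategy}

The fluctuations of $\mu_t$ around $1$ have size $n^{-1/2}$, and they need a time of order $T$ to become visible. By then only frequencies close to $\pm k$ matter, so that locally $\mu_t-1$ is a small sinusoid. From there the agents follow a periodic solution $F$ of \eqref{kinetic} (Proposition~\ref{prop:select}). The decay of the variance shows that $F$ converges to $\Sigma_w$ with $\kappa(w)<1$ (Proposition~\ref{prop:F}). Thanks to this inequality the gaps between the peaks are emptied at an exponential rate, before any defect of the pattern can arrive. After that the peaks never interact again (Proposition~\ref{prop:freeze}).

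In this section we show that the process can be replaced locally by a process on a circle, and that the latter follows \eqref{kinetic} over long times.

\subsection{Localization}

Consider the process on $\R$, and identify $\T_\ell$ with $[-\ell/2,\ell/2)$. Let $\mu_t'$ be the process on $\T_\ell$ formed by the agents that start in this interval, driven by the same clocks. Let $\tau'$ be the first time at which some closed arc of length $2$ has $\mu'_t$-mass larger than $3$.

\begin{lemma}\label{lem:local}
There is an absolute constant $C_*$ such that
\[
\PP\Bigl(\int e^{-|x|}\de|\mu_t-\mu_t'|>e^{-\ell/4},\ \tau'>t\Bigr)\le e^{C_*t+\ell/4}\Bigl(e^{-\ell/2}+\E\int_{|x|\ge\ell/2}e^{-|x|}\de\mu_0\Bigr).
\]
\end{lemma}

\begin{proof}
At time $0$ we mark the agents outside $[-\ell/2,\ell/2)$. When a pair interacts in at least one of the two systems we mark both agents, unless both are unmarked and they interact on $\R$. An unmarked agent then has the same position $x_i=x_i'$ in both systems. Hence the integral in the statement is at most
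\[
\Phi:=\frac1n\sum_{i\text{ marked}}\bigl(e^{-|x_i|}+e^{-|x_i'|}\bigr),
\]
where the second term is omitted for agents that are not on the circle.

Before time $\tau'$ the drift of $\Phi$ has three contributions. Unmarked pairs that interact across the point $\pm\ell/2$ contribute at most $Ce^{-\ell/2}$. A marked agent interacts with unmarked ones at rate at most $6$, and each such event increases $\Phi$ by at most $C$ times the term of that agent. This contributes $C\Phi$. Finally, $e^{-|x|}$ is convex away from $0$, both on the line and on the circle. An interaction of two marked agents can therefore increase $\Phi$ only if both lie in $[-1,1]$, and this contributes $C\Phi^2$.

Thus $e^{-C_*t}(\Phi+e^{-\ell/2})$, stopped at $\tau'$ or when $\Phi$ first exceeds $e^{-\ell/4}$, is a supermartingale. Markov's inequality gives the claim.
\end{proof}

\subsection{Estimates on the collision operator}

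For $M\ge\ell$ we define on $\T_\ell$
\[
\|g\|_M:=\sup_\xi e^{-|\xi|/M}|\hat g(\xi)|,\qquad [h]:=\frac1\ell\sum_\eta(1+|\eta|)|\hat h(\eta)| .
\]

\begin{lemma}\label{lem:Q}
Let $g=\mu-f$, where $\mu\ge0$ has mass at most $2\ell$ and $0\le f\le B$, with $B\ge1$. Then for all smooth $h$, all intervals $I$ of length at most $\ell$, and all $\xi\in\R$,
\begin{align}
\Bigl|\int_Ie^{-i\xi x}g(\mathrm dx)\Bigr|&\le Ce^{|\xi|/M}\log M\,\|g\|_M+CB/M,\label{Q1}\\
\|Q(g,g)\|_M&\le C\log M\,\|g\|_M^2+CB\ell/M,\label{Q2}\\
\|Q(h,g)\|_M&\le C[h]\bigl(\|g\|_M+B\ell/M\bigr).\label{Q3}
\end{align}
\end{lemma}

\begin{proof}
We extend $g$ periodically to $\R$. Let $\chi$ be the convolution of $\one_I$ with the Gaussian density of variance $M^{-2}$. Then $|\chi-\one_I|\le\chi_1$, where $\chi_1(x):=\sum_{y\in\partial I}e^{-M^2(x-y)^2/2}$. The Fourier transforms on $\R$ satisfy
\[
|\hat\chi(\eta)|\le\min\{\ell,2/|\eta|\}e^{-\eta^2/2M^2},\qquad|\hat\chi_1(\eta)|\le CM^{-1}e^{-\eta^2/2M^2}.
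\]
Summing over any translate of the lattice $\frac{2\pi}\ell\Z$ we get
\begin{equation}\label{sums}
\frac1\ell\sum_\eta|\hat\chi(\eta)|e^{2|\eta|/M}\le C\log M,\qquad\frac1\ell\sum_\eta|\hat\chi_1(\eta)|e^{2|\eta|/M}\le C .
\end{equation}
The first bound gives \eqref{Q1} with $\chi$ in place of $\one_I$. Since $|g|\le\mu+f=g+2f$, the error is at most $\int\chi_1(g+2f)\le C\|g\|_M+CB/M$.

For \eqref{Q2} we take $I=[-1,1]$ and replace $\one_I(x-y)$ by $\chi(x-y)$ in the definition of $Q$. The coefficient in \eqref{fourier} becomes $\hat\chi(\eta-\frac\xi2)-\frac12\hat\chi(\eta)-\frac12\hat\chi(\zeta)$. Since
\[
|\eta|+|\zeta|\le|\xi|+2\min\{|\eta-\tfrac\xi2|,|\eta|,|\zeta|\},
\]
the modified operator has norm at most $C\log M\|g\|_M^2$, by \eqref{sums}. The error in each Fourier coefficient is at most
\[
2\iint\chi_1(x-y)\,(\mu+f)^{\otimes2}=2\iint\chi_1(x-y)\,g^{\otimes2}+8\iint\chi_1(x-y)\,\mu\otimes f\le C\|g\|_M^2+\frac{CB\ell}M .
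\]
Finally \eqref{Q3} follows from \eqref{fourier}, using $|\hat g|\le3B\ell$ in the terms where the frequency of $h$ exceeds $M$ in modulus.
\end{proof}

\subsection{Approximation by the kinetic equation}

\begin{lemma}\label{lem:approx}
Consider the process on $\T_\ell$ with total mass at most $2\ell$, where $\ell\le T^2$ and $\ell\le M\le n$. With high probability, uniformly in the initial configuration,
\begin{equation}\label{noise}
\sup_{t\le T}\|m_t\|_M\le T^4n^{-1/2}.
\end{equation}
For every $G>0$ there are constants $c_G,C_G>0$ such that on this event the following holds. Let $f\ge0$ solve \eqref{kinetic} on $[0,\bar t]$, with $\bar t\le T$ and $\sup_t[f-1]+\int_0^{\bar t}[f-1]\de t\le G$. Assume that
\[
\e_0\ge\|\mu_0-f(0)\|_M+T^4n^{-1/2}+\ell/M,\qquad \e_0e^{\sigma_*\bar t}\log M\le c_G .
\]
Then $\|\mu_t-f(t)\|_M\le C_G\e_0e^{\sigma_*t}$ for all $t\le\bar t$.
\end{lemma}

\begin{proof}
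By Bernstein's inequality \cite[Appendix~B]{SW}, a martingale that starts at $0$, with jumps at most $b$ and bracket at most $V$, reaches modulus $x$ with probability at most $2\exp(-x^2/(2V+2bx))$. For the real and imaginary parts of $\hat m_t(\xi)$ we have $b=4/n$ and $V\le CT^5/n$. Thus $\sup_{t\le T}|\hat m_t(\xi)|\le T^4n^{-1/2}$ except with probability $Ce^{-cT^3}$. We sum over $|\xi|\le n^2$. For larger $\xi$ the deterministic bound $|\hat m_t|\le C\ell^2T$, which follows from \eqref{weak}, is enough. This proves \eqref{noise}.

For $g_t=\mu_t-f(t)$, Duhamel's formula reads
\begin{equation}\label{duhamel}
\hat g_t(\xi)=Z_t(\xi)+\int_0^te^{\sigma(\xi)(t-s)}\bigl(2Q(f-1,g_s)+Q(g_s,g_s)\bigr)^\wedge(\xi)\de s,
\end{equation}
where $Z_t(\xi):=e^{\sigma(\xi)t}\hat g_0(\xi)+\int_0^te^{\sigma(\xi)(t-s)}\de\hat m_s(\xi)$. An integration by parts gives
\begin{equation}\label{Z}
|Z_t(\xi)|\le2\e_0e^{|\xi|/M}\max\{1,e^{\sigma(\xi)t}\}.
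\end{equation}
By Lemma~\ref{lem:Q}, the function $y(t):=e^{-\sigma_*t}\|g_t\|_M$ satisfies
\[
y(t)\le C(1+G)^2\e_0+C\int_0^t\bigl([f-1]+e^{\sigma_*s}y(s)\log M\bigr)y(s)\de s .
\]
Gr\"onwall's inequality gives $y(t)\le C_G\e_0$ as long as $\log M\int_0^te^{\sigma_*s}y\de s\le1$. If $c_G$ is small, this condition persists up to time $\bar t$.
\end{proof}

\section{Aggregation in peaks of a periodic solution}\label{sect:peaks}

\begin{proposition}\label{prop:F}
Equation \eqref{kinetic} has a smooth positive solution $F(t,x)$, $t\in\R$, which is even and $\lambda$-periodic in $x$ and satisfies
\begin{equation}\label{ancient}
[F(t)-1-2e^{\sigma_*t}\cos kx]=O(e^{2\sigma_*t})\qquad\text{as }t\to-\infty .
\end{equation}
As $t\to\infty$, $F(t)$ converges in the sense of measures to $\Sigma_w$, for some $w\in(0,w_c)$.
\end{proposition}

\subsection{The truncated variance}

A nonnegative, even, $\lambda$-periodic solution with mean $1$ is determined by the probability measure $\nu_t:=p^{-1}F(t,x)\de x$ on $[0,p]$. A point $x\in[0,p]$ can interact with the three images $y$, $-y$, $2p-y$ of a point $y\in[0,p]$. Therefore
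\begin{equation}\label{folded}
\frac{\mathrm d}{\mathrm dt}\int\vphi\de\nu_t=p\iint K_\vphi\de\nu_t\de\nu_t ,
\end{equation}
with a symmetric kernel $K_\vphi$. Writing $\bar\vphi:=\frac12(\vphi(x)+\vphi(y))$ and $b:=2p-1$, we have for $x\le y$
\[
K_\vphi=\one_{\{y-x\le1\}}\bigl(\vphi(\tfrac{x+y}2)-\bar\vphi\bigr)+\one_{\{x+y\le1\}}\bigl(\vphi(\tfrac{y-x}2)-\bar\vphi\bigr)+\one_{\{x+y\ge b\}}\bigl(\vphi(p-\tfrac{y-x}2)-\bar\vphi\bigr).
\]
We introduce the truncated variance $V$ and the dissipation $\psi$:
\[
\phi(x):=\min\{x^2,\tfrac56\},\qquad V(t):=\int\phi\de\nu_t,\qquad\psi(x):=\tfrac12\min\{x^2,\tfrac14\}\one_{\{x\le1\}} .
\]

\begin{lemma}\label{lem:variance}
We have $V'\le-2p\bigl(1-\frac{36}5V\bigr)\int\psi\de\nu_t$.
\end{lemma}

\begin{proof}
By \eqref{folded} it is enough to show that, for $0\le x\le y\le p$,
\[
K:=K_\phi(x,y)\le R:=\psi(x)\bigl(7.2\,\phi(y)-1\bigr)+\psi(y)\bigl(7.2\,\phi(x)-1\bigr).
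\]
Let $x_*:=\sqrt{5/6}\approx0.91287$, and note that $b\approx1.25147$.

\step{Case 1: $x+y\le1$.} This case expresses the halving of the variance:
\[
K=-\tfrac12x^2-\bigl(\phi(y)-\tfrac12y^2\bigr)\le-\psi(x)-\psi(y)\le R .
\]

\step{Case 2: $y>1$.} Here $R=5\psi(x)$ and $K\le\frac56-\phi(x)$, which is sufficient if $x\ge\frac12$. If $x<\frac12$, then $K\le\max\{P,0\}$, where
\[
P:=\tfrac12\bigl((x+p)^2+q^2\bigr)-x^2-\tfrac56\le-\tfrac12x^2+1.13x-0.19\le\tfrac52x^2=R .
\]

\step{Case 3: $y\le1$ and $1<x+y<b$.} Only the first term of $K$ is present, and $\psi(y)=\frac18$. If $y>x_*$, then $x<\frac12$ and
\[
R-K\ge3.4x^2-\tfrac18-\tfrac14(x+1)^2+\tfrac12x^2+\tfrac5{12}=3.65x^2-\tfrac12x+\tfrac1{24}>0 .
\]
If $y\le x_*$, then $K=-\frac14(y-x)^2$. For $x\ge\frac12$ we have $R\ge0$. For $x<\frac12$ we use $y>1-x$ and obtain $R-K\ge3.6\omega^2-\omega+\frac18>0$, where $\omega=x(1-x)$.

\step{Case 4: $y\le1$ and $x+y\ge b$.} Now $x\ge b-1>\frac14$, $\psi(y)=\frac18$, and
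\[
K=\phi(\tfrac{x+y}2)+\phi(p-\tfrac{y-x}2)-\phi(x)-\phi(y).
\]
In the direction $(1,1)$ the function $R$ is nondecreasing. The derivative of $K$ in this direction is positive only if $\frac{x+y}2<x_*<y$. It then equals $y-x$, while the derivative of $R$ is $6.8x$ for $x<\frac12$ and $1.8x$ for $x>\frac12$. So $R-K$ is nondecreasing, and we may assume that $x+y=b$. Then $K=\frac14b^2+\phi(x+\frac12)-x^2-\phi(y)$.

For $x\le b-x_*$ we get $R-K\ge3.4x^2-x+0.066>0$, since $x>\frac14$. For $x\ge\frac12$ we get
\[
R-K=1.9(x^2+y^2)-\tfrac14b^2-\tfrac{13}{12}\ge0.7b^2-\tfrac{13}{12}>0.01 .
\]
For $b-x_*\le x\le\frac12$ we have
\[
R-K=E(x)-\phi(x+\tfrac12),\qquad E:=3.6(xy)^2-2xy+0.4x^2+\tfrac34b^2-\tfrac18 .
\]
In this range $0.3<xy<0.38$, so that $E'=(7.2xy-2)(y-x)+0.8x\in(0,1)$. The minimum of $R-K$ is therefore attained at $x=x_*-\frac12$, where it is larger than $0.02$.
\end{proof}

The next lemma is proved in Appendix~\ref{sect:appendix}.

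\begin{lemma}\label{lem:entry}
There is a smooth, positive, even, $\lambda$-periodic solution $F$ of \eqref{kinetic}, defined for all $t\in\R$, which satisfies \eqref{ancient} and $V(t_0)<\frac5{36}$ at some time $t_0$.
\end{lemma}

\subsection{Convergence and mass of the minor peaks}

\begin{proof}[Proof of Proposition~\ref{prop:F}]
Let $F$ be given by Lemma~\ref{lem:entry}. For $t\ge t_0$ we consider the second moments around the two peaks,
\[
u(t):=\int_{[0,1]}x^2\de\nu_t,\qquad\tilde u(t):=\int_{(1,p]}(p-x)^2\de\nu_t .
\]

\step{Step 1: the major peak.} By Lemma~\ref{lem:variance} the function $v:=\frac65V<\frac16$ decreases to a limit $w$, and $u$ is integrable on $(t_0,\infty)$. As $u'$ is bounded, $u\to0$. Moreover $|\nu_t((1,p])-v|\le\frac65u$.

\step{Step 2: $w>0$.} Let $I=[p-\frac q2,p]$, and consider $K_{\one_I}(x,y)$ for $x\le y$. It is nonnegative if $y\notin I$, and zero if $x,y\in I$. If $y\in I$ and $1<x<p-\frac q2$, it is again nonnegative, because $p-\frac{y-x}2\in I$. If $y\in I$ and $x<\frac q2$, there is no interaction. Hence
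\[
\frac{\mathrm d}{\mathrm dt}\nu_t(I)\ge-2p\,\nu_t([\tfrac q2,1])\,\nu_t(I)\ge-Cu\,\nu_t(I).
\]
Since $F(t_0)>0$ and $u$ is integrable, $\nu_t(I)$ stays bounded away from zero. Thus $w>0$.

\step{Step 3: the minor peak.} Take $\vphi=(p-x)^2\one_{(1,p]}$. For $x,y>1$ the variance is halved again: $K_\vphi=-\bar\vphi$. For the other pairs $K_\vphi\le0$, unless one of the two points lies in $[\frac12,1]$. Therefore
\[
\tilde u'\le-p\,\nu_t((1,p])\,\tilde u+Cu .
\]
Consequently $\tilde u$ is integrable and tends to zero, and $F(t)\to\Sigma_w$.

\step{Step 4: $w<w_c$.} Suppose that $w\ge w_c$, so that $\kappa(v(t))\ge1$ for all $t\ge t_0$. Let $I_1,\dots,I_4$ be the $0.01$-neighbourhoods of the intervals
\[
p[\tfrac27,\tfrac37],\qquad p[\tfrac17,\tfrac3{14}],\qquad p[\tfrac47,\tfrac57],\qquad p[\tfrac{11}{14},\tfrac67].
\]
All their points are within distance $1$ of all points of $P_0=[-0.01,0.01]$ and $P_1=p+P_0$. Taking the midpoint with a point of $P_0$ maps $I_3\cup I_4$ into $I_1$, and $I_1$ into $I_2$. With a point of $P_1$ it maps $I_1\cup I_2$ into $I_3$, and $I_3$ into $I_4$.

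The masses of $P_0$ and $P_1$ are $\lambda(1-v)$ and $\lambda v$, up to $O(u+\tilde u)$, and the loss rate in \eqref{kinetic} is at most $\lambda$. Set $X_i:=\int_{I_i}F$, $\alpha=2(1-v)$ and $\beta=2v$. Up to errors bounded by $C(u+\tilde u)\sum_iX_i$,
\begin{align*}
X_1'&\ge\lambda\bigl(\alpha(X_3+X_4)-X_1\bigr),&X_2'&\ge\lambda(\alpha X_1-X_2),\\
X_3'&\ge\lambda\bigl(\beta(X_1+X_2)-X_3\bigr),&X_4'&\ge\lambda(\beta X_3-X_4).
\end{align*}
The combination $X:=\beta(1+\alpha)X_1+\beta X_2+X_3+\alpha\beta(1+\alpha)X_4$ therefore satisfies
\[
X'\ge\lambda(\kappa(v)-1)X_3-C(u+\tilde u+|v'|)X .
\]
As $u+\tilde u+|v'|$ is integrable, $X$ does not tend to zero. This contradicts $X\le Cu$.
\end{proof}

From now on $w$ is this constant and $\Sigma:=\Sigma_w$.

\section{The linearized equation and the selection of the period}\label{sect:linear}

Let $U:=(\log T)^2$. We denote by $\dist_y(\mu,\Sigma)$ the supremum of $\langle\mu-\Sigma,\vphi\rangle$ over all $1$-Lipschitz functions $\vphi$ supported in $[y-5,y+5]$.

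\begin{proposition}\label{prop:select}
In the setting of Theorem~\ref{thm:main}, place the origin at $z$. There is a random $\rho\in[0,\lambda)$ with the following property. For every $\delta>0$ there is a stopping time $t_2$, at which $\rho$ is known, such that with high probability
\[
\sup_{|y|\le U}\dist_y\bigl(\mu_{t_2}(\cdot+\rho),\Sigma\bigr)\le\delta .
\]
\end{proposition}

\begin{proof}
Let $a:=e^{-\sigma_*U}$. For large $n$ this number is smaller than any fixed power of $1/T$, and larger than any fixed power of $1/n$. Define $t_1$ by
\[
n^{-1/2}T^{-1/4}e^{\sigma_*t_1}=a .
\]
Then $t_1\sim T/(2\sigma_*)$, and in particular $t_1<T$.

\step{Step 1: the linear phase.} Let $\ell:=(8C_*+16)T$, let $\mu_t'$ be the process on $\T_\ell$ from Lemma~\ref{lem:local}, and let $g_t:=\mu'_t-1$. Each $\hat g_0(\xi)$ is a sum of independent centred variables bounded by $2/n$, with total variance at most $\ell/n$. As in the proof of \eqref{noise}, we have $\|g_0\|_n\le T^4n^{-1/2}$ with high probability. Lemma~\ref{lem:approx}, with $f=1$ and $M=n$, and \eqref{Q1} then give with high probability
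\begin{equation}\label{good}
\|g_t\|_n\le CT^4n^{-1/2}e^{\sigma_*t},\qquad\sup_{I\text{ arc}}|g_t(I)|\le T^6a\qquad\text{for all }t\le t_1 .
\end{equation}
By Lemma~\ref{lem:local}, with high probability $\int e^{-|x|}\de|\mu_{t_1}-\mu_{t_1}'|\le n^{-4}$. As every agent has mass $1/n$, the two measures then coincide on $[-T,T]$.

By \eqref{good} and \eqref{Q2}, the integral in \eqref{duhamel} has norm at most $CT^{10}a^2$ at time $t_1$. By \eqref{Z}, the part of $Z_{t_1}$ with $||\xi|-k|>1$ has norm at most $n^{-c}$. Hence
\begin{equation}\label{envelope}
\bigl\|\mu'_{t_1}-1-2\operatorname{Re}\bigl(A(x)e^{ikx}\bigr)\bigr\|_n\le CT^{10}a^2,\qquad A(x):=\frac1\ell\sum_{|\xi-k|\le1}Z_{t_1}(\xi)e^{i(\xi-k)x},
\end{equation}
and $|A|\le CT^5a$.

\step{Step 2: size and variation of the amplitude.} For $r\in\{0,1\}$ and fixed $x$, the $r$-th derivative of $A$ is
\begin{equation}\label{Amart}
A^{(r)}(x)=\langle g_0,\vphi_{t_1}\rangle+\int_0^{t_1}\langle\mathrm dm_t,\vphi_{t_1-t}\rangle,
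\end{equation}
where $\vphi_t(y):=\ell^{-1}\sum_{|\xi-k|\le1}(i(\xi-k))^re^{\sigma(\xi)t+i(\xi-k)x-i\xi y}$. In this sum $\sigma_*-\sigma(\xi)\asymp(\xi-k)^2$. Since $\ell\gg\sqrt T$, Parseval's identity gives $\|\vphi_t\|_2^2\asymp e^{2\sigma_*t}(1+t)^{-r-1/2}$ for $t\le T$. Therefore
\begin{equation}\label{L2}
\frac1n\|\vphi_{t_1}\|_2^2\asymp\frac1n\int_0^{t_1}\|\vphi_t\|_2^2\de t\asymp a^2T^{-r}.
\end{equation}

Any function $\vphi$ with frequencies in $\{||\xi|-k|\le1\}$ satisfies $\|\vphi\|_{C^1}\le C\|\vphi\|_2$ and
\[
\iint_{|y-y'|\le1}|\Delta\vphi|^2\de y\de y'=\frac1\ell\sum_\xi|\hat\vphi(\xi)|^2\int_{-1}^1\bigl(1-\cos\tfrac{\xi s}2\bigr)^2\de s\asymp\|\vphi\|_2^2 .
\]
As long as \eqref{good} holds, replacing $\mathrm dy\de y'$ by $\mu_t'\otimes\mu_t'$ changes this integral by a factor $1+O(T^7a)$. This follows by integrating by parts in one variable at a time.

We stop the martingale in \eqref{Amart} when \eqref{good} first fails, which with high probability has no effect. By \eqref{bracket} and \eqref{L2}, the second moment of the resulting variable is at most $Ca^2T^{-r}$. Hence $|A(0)|/a$ is bounded in probability, and with high probability
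\begin{equation}\label{slow}
\int_{|x|\le U^2}|A'(x)|\de x\le aT^{-2/5}.
\end{equation}

For a lower bound on $|A(0)|$ we condition on an initial configuration with $\|g_0\|_n\le T^4n^{-1/2}$. The martingale part of $a^{-1}\operatorname{Re}A(0)$ has jumps $O(T^{1/4}n^{-1/2})$. With high probability its bracket at time $t_1$ is $(1+o(1))v_n$, where $v_n\asymp1$ is deterministic. By the martingale central limit theorem \cite[Chapter~VIII, \S3]{JS}, a martingale with these two properties is asymptotically $\mathcal N(0,v_n)$. Whatever the value of the first term in \eqref{Amart}, it follows that $\limsup\PP(|A(0)|\le\e a)\le C\e$. Thus the variables
\[
s_0:=\sigma_*^{-1}\log(|A(0)|/a)
\]
are tight. We choose $\rho\in[0,\lambda)$ with $A(0)e^{ik\rho}=|A(0)|$, and we set $s_0=\rho=0$ if $A(0)=0$.

\step{Step 3: the nonlinear phase.} Fix $s$ such that $\sup_y\dist_y(F(s),\Sigma)\le\delta/2$, and let $t_2:=t_1+(U-s_0+s)_+$. By tightness it is enough to argue on an event where $|s_0|$ is bounded by a constant. We condition on the history up to time $t_1$.

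Let $\ell':=\lambda\lfloor(\log T)^3\rfloor$ and $M:=T/a$. At time $t_1$ we start a process $\mu''$ on $\T_{\ell'}$ with the agents in $\rho+[-\ell'/2,\ell'/2)$. We compare it with
\[
f(t,x):=F(t-t_1-U+s_0,\,x-\rho).
\]
By \eqref{ancient}, $f(t_1)=1+2\operatorname{Re}(A(0)e^{ikx})+O(a^2)$ uniformly. We apply \eqref{Q1} to the difference in \eqref{envelope} and use \eqref{slow}. This gives, on $\T_{\ell'}$,
\[
\|\mu''_{t_1}-f(t_1)\|_M\le CT^{11}a^2+C\ell'aT^{-2/5}\le aT^{-1/3}.
\]
Since $\log M\le CU$ and $e^{\sigma_*(t_2-t_1)}\le C/a$, Lemma~\ref{lem:approx} applies with $\e_0=2aT^{-1/3}$ and with $G$ depending only on $s$. Together with \eqref{Q1} it shows that, with high probability,
\[
\sup_{t_1\le t\le t_2}\ \sup_{I\text{ arc}}|(\mu_t''-f(t))(I)|\le CUT^{-1/3}\to0 .
\]
In particular, arcs of length $2$ have $\mu''_t$-mass at most $\lambda+o(1)<3$.

By Step~1, $\int_{|x-\rho|\ge\ell'/2}e^{-|x-\rho|}\de\mu_{t_1}\le Ce^{-\ell'/2}$. Moreover $t_2-t_1=o(\ell')$. Lemma~\ref{lem:local} therefore shows that, with high probability, the total variation of $\mu_{t_2}-\mu_{t_2}''$ on $\{|x-\rho|\le\ell'/8\}$ is at most $e^{-\ell'/8}$. As $f(t_2)=F(s,\cdot-\rho)$ and $\ell'\gg U$, the proposition follows.
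\end{proof}

\section{Proof of the main result}\label{sect:proof}

It remains to prove the following stability property. No assumption is made on the agents far from the origin.

\begin{proposition}\label{prop:freeze}
For every $J\in\N$ and $\e>0$ there is $\delta>0$ with the following property. If a finite configuration on $\R$ satisfies $\sup_{|y|\le U}\dist_y(\mu_0,\Sigma)\le\delta$, then with high probability, uniformly in $\mu_0$, the conclusion \eqref{final} holds with $z+\rho=0$.
\end{proposition}

We write $z_j:=(j+\frac12)p$ for the centre of the $j$-th gap. We say that the $j$-th peak of a measure $\mu$ is \emph{$\e_1$-intact} if
\[
\bigl|\mu(\{|x-jp|\le\e_1\})-\bar m_j\bigr|\le\e_1,\qquad\mu(\{\e_1<|x-jp|\le p-\e_1\})\le\e_1 .
\]

\subsection{Preservation of the peaks}

Let $D_t(\zeta)$ be the sum of the functions $\frac1n\min\{\zeta-x,y-\zeta\}_+$ over all interactions, between opinions $x\le y$, that occur up to time $t$. Then $D_t\ge0$ is nondecreasing in $t$, and $D_t''=\mu_0-\mu_t$.

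\begin{lemma}\label{lem:intact}
For every $\e_1>0$ there is $\delta_1\in(0,1)$ such that, if $\dist_{z_j}(\mu_0,\Sigma)\le\delta_1$, the following holds.
\begin{itemize}
\item[(i)] If $D_t(z_j)\le1$, then $\mu_t([z_j-2,z_j+2])\le C$, with an absolute constant $C$.
\item[(ii)] If $D_t(z_{j-1})\le\delta_1$ and $D_t(z_j)\le\delta_1$, then the $j$-th peak of $\mu_t$ is $\e_1$-intact.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $H\ge0$ with $H''=\mu_0$ and $H(z_j)=0$. Then $H\le C$ on $[z_j-4,z_j+4]$. The convex function $H-D_t$ is at most $C$ on this interval, and at least $-1$ at its centre. Hence its slope is bounded on $[z_j-3,z_j+3]$. Its second derivative is $\mu_t$, so (i) follows.

For (ii), consider a sequence of counterexamples with $\delta_1\to0$; by periodicity we may take $j$ fixed. The functions $D_t$ are uniformly Lipschitz on $[(j-1)p,(j+1)p]$. Any limit $D\ge0$ satisfies $D''\le\Sigma$, so it is concave on each of the two gaps. It vanishes at their centres, and hence identically. Thus $\mu_t\to\Sigma$ on $((j-1)p,(j+1)p)$, which is a contradiction.
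\end{proof}

\subsection{Decay of the mass in a gap}

Let $\eta:=10^{-4}$ and $\vphi_0(y):=\dist\bigl(y,\R\setminus[\eta,p-\eta]\bigr)^2$.

\begin{lemma}\label{lem:gap}
There are a function $\vphi$ with $\vphi_0\le\vphi\le C\vphi_0$ and constants $c_0,\bar\e>0$ such that, for every locally finite measure $\mu\ge0$,
\[
\langle Q(\mu,\mu),\vphi\rangle\le C\mu([z_0-2,z_0+2])\langle\mu,\vphi\rangle .
\]
If the peaks $0$ and $1$ of $\mu$ are $\e_1$-intact with $\e_1\le\bar\e$, then $\langle Q(\mu,\mu),\vphi\rangle\le-c_0\langle\mu,\vphi\rangle$.
\end{lemma}

\begin{proof}
Every $\vphi$ comparable to $\vphi_0$ satisfies
\begin{equation}\label{doubling}
\vphi(\tfrac{x+y}2)\le C(\vphi(x)+\vphi(y))\qquad\text{for }|x-y|\le1 .
\end{equation}
Indeed, $\vphi_0$ is monotone on each side of $z_0$. If $x$ and $y$ lie on opposite sides, one of them is within $\frac12$ of $z_0$, where $\vphi_0\ge c$. The first claim follows from \eqref{doubling}.

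\step{Step 1: a weight for the branching.} Let $B:=[0.1255,\,p-0.1255]$. Set $l(y)=0$ for $y\le0.2508$, $l(y)=1$ for $0.2508<y\le0.501$, and $l(y)=2$ for $y>0.501$. Let $y\in B$ and $|x|\le\eta$. If $l(y)=0$, then $\frac{x+y}2\notin B$; otherwise $l(\frac{x+y}2)\le l(y)-1$.

Let $\alpha,\beta$ be as in \eqref{kappa}. Since $\kappa(w)<1$, the system
\[
a_2=(\alpha+\alpha^2)(1+b_2),\qquad b_2=(\beta+\beta^2)(1+a_2)
\]
has a positive solution. Set $a_0=b_0=0$, $a_1=\alpha(1+b_2)$, $b_1=\beta(1+a_2)$, and
\[
\vphi_1(y):=\one_B(y)\bigl(1+a_{l(y)}+b_{l(p-y)}\bigr).
\]
Then for $y\in B$ and $|x|\le\eta$
\begin{equation}\label{branch}
\alpha\vphi_1(\tfrac{x+y}2)\le a_{l(y)},\qquad\beta\vphi_1(\tfrac{p+x+y}2)\le b_{l(p-y)} .
\end{equation}
We define $\vphi:=\vphi_0+\frac2w\vphi_1$.

\step{Step 2: interactions with the peaks.} Let $P_0=[-\eta,\eta]$, $P_1=p+P_0$, $P=P_0\cup P_1$, and
\[
\Gamma\vphi(y):=\int_P\one_{\{|x-y|\le1\}}\bigl(2\vphi(\tfrac{x+y}2)-\vphi(y)\bigr)\mu(\mathrm dx).
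\]
Assume first that $\mu(P_0)=\bar m_0$ and $\mu(P_1)=\bar m_1$.

A point $y\in(\eta,p-\eta)\setminus B$ interacts with all of the nearer peak, and not with the other one. Each interaction divides $\vphi_0$ at least by $4$ and does not lead into $B$. Hence $\Gamma\vphi(y)\le-\frac12\lambda w\vphi(y)$.

For $y\in B$, let $\vartheta_0,\vartheta_1\in[0,1]$ be the fractions of the two peaks within distance $1$ of $y$. By \eqref{branch},
\[
\Gamma\vphi_1(y)\le\lambda\vartheta_0\bigl(a_{l(y)}-(1-w)\vphi_1(y)\bigr)+\lambda\vartheta_1\bigl(b_{l(p-y)}-w\vphi_1(y)\bigr).
\]
The right-hand side equals $-\lambda$ when $\vartheta_0=\vartheta_1=1$. If $\vartheta_0<1$, then $\vartheta_1=1$ and $l(p-y)=0$. The right-hand side is then at most $-\lambda w$ for $\vartheta_0=0$, and by linearity for all $\vartheta_0$. The case $\vartheta_1<1$ is analogous. Since $\Gamma\vphi_0\le\lambda$, we get $\Gamma\vphi\le-\lambda$ on $B$.

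Outside $(\eta,p-\eta)$ we have $\Gamma\vphi=0$, by \eqref{doubling}. Altogether $\Gamma\vphi\le-2c_0\vphi$ for some $c_0>0$.

\step{Step 3: conclusion.} If the peaks are $\e_1$-intact with $\e_1\le\eta$, the masses $\mu(P_i)$ are correct up to $2\e_1$. By \eqref{doubling} this changes $\Gamma\vphi$ by at most $C\e_1\vphi$. The pairs with a member in $P$ contribute $\langle\mu,\Gamma\vphi\rangle$ to $\langle Q(\mu,\mu),\vphi\rangle$. The remaining pairs contribute at most $C\mu([-1,p+1]\setminus P)\langle\mu,\vphi\rangle\le C\e_1\langle\mu,\vphi\rangle$. This proves the second claim for small $\bar\e$.
\end{proof}

\subsection{Continuation argument}

\begin{proof}[Proof of Proposition~\ref{prop:freeze}]
Fix $\e_1\le\bar\e$ small compared with $\e$, let $\delta_1$ be given by Lemma~\ref{lem:intact}, and let $\delta\le\delta_1$. We transport the function $\vphi$ of Lemma~\ref{lem:gap} to the $j$-th gap by a symmetry of $\Sigma$, and denote by $Y_j(t)$ its integral against $\mu_t$. Set
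\[
\tau_j:=\inf\{t:D_t(z_j)>\delta_1\},\qquad\tau_j^*:=\min\{\tau_{j-1},\tau_j,\tau_{j+1}\}.
\]
We only use indices $|j|\le U/2$, for which $Y_j(0)\le C\delta$.

\step{Step 1: evolution of one gap.} By Lemmas~\ref{lem:intact} and~\ref{lem:gap}, the drift of $Y_j$ is at most $-c_0Y_j$ before $\tau_j^*$, and at most $C_1Y_j$ before $\tau_j$. Here $C_1\ge c_0$ is an absolute constant. Before $\tau_j$ the drift of $D_t(z_j)$ is at most $CY_j$, because an interaction across $z_j$ involves an agent within distance $\frac12$ of $z_j$.

Up to time $\tau_j$, both processes make jumps of size $O(1/n)$ at rate $O(n)$. Let $t_*:=3T/c_0$. By Doob's inequality, with high probability all their martingale parts are bounded by $n^{-1/3}$ up to time $t_*\wedge\tau_j$. On this event we have, for $t\le t_*$,
\begin{align}
Y_j(t)&\le C\delta e^{-c_0t}+2n^{-1/3}&&\text{if }t\le\tau_j^*,\label{Y1}\\
Y_j(t)&\le\bigl(Y_j(s)+2n^{-1/3}\bigr)e^{C_1(t-s)}&&\text{if }s\le t\le\tau_j,\label{Y2}\\
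D_t(z_j)&\le C\int_0^tY_j(s)\de s+n^{-1/3}&&\text{if }t\le\tau_j.\label{Y3}
\end{align}

\step{Step 2: defects advance more and more slowly.} Let $\theta:=c_0/(20C_1)$. Define $r_0:=0$ and $r_i:=(1+\theta)^{i-I}t_*$ for $1\le i\le I$, where $I$ is the least integer for which $r_1\le1$. Then $I\le C\log T=o(U)$ and $r_{i+1}-r_i\le1+\theta r_i$. We claim that
\begin{equation}\label{induction}
\tau_j>r_i\qquad\text{for }|j|\le J+2+I-i .
\end{equation}
This is clear for $i=0$. Assume it for some $i<I$, and let $|j|\le J+1+I-i$. Then $\tau_j^*>r_i$. Using \eqref{Y1} up to time $r_i$ and \eqref{Y2} afterwards, we find
\[
Y_j(t)\le C\delta e^{-c_0t/2}+Cn^{-1/6}\qquad\text{for }t\le r_{i+1}\wedge\tau_j,
\]
with $C$ independent of $i$. Here we used that $C_1\theta t_*=0.15\,T$. By \eqref{Y3}, $D_t(z_j)\le C\delta+o(1)<\delta_1$ for these $t$, provided that $\delta$ is small. Hence $\tau_j>r_{i+1}$, which proves \eqref{induction}.

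\step{Step 3: the gaps become empty.} By \eqref{induction}, with high probability $\tau_j^*>t_*$ for all $|j|\le J+1$. The process $e^{c_0t}Y_j(t)$, stopped at $\tau_j^*$, is a supermartingale. Therefore
\[
\PP\bigl(Y_j(t_*)>n^{-2},\ \tau_j^*>t_*\bigr)\le C/n .
\]
Since each agent has mass $1/n$, for large $n$ the bound $Y_j(t_*)\le n^{-2}$ implies that the interval $(jp+2\eta,(j+1)p-2\eta)$ contains no agent. This interval is longer than $1$, so it stays empty forever.

For $|j|\le J$, the agents within $2\eta$ of $jp$ thus form an isolated group. They converge to a single cluster, located at their barycentre at time $t_*$. At that time the $j$-th peak is $\e_1$-intact by Lemma~\ref{lem:intact}. Hence the mass and the position of the cluster differ from $\bar m_j$ and $jp$ by at most $C\e_1\le\e$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The description \eqref{final} follows from Propositions~\ref{prop:select} and~\ref{prop:freeze} and the strong Markov property.

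Let $\mathsf N$ be the number of clusters. Fix $J$, and let $\mathsf N(z)\le J\lambda+1$ be the number of clusters in $[z,z+J\lambda)$, so that $\int_\R\mathsf N(z)\de z=J\lambda\mathsf N$. Since \eqref{final} holds along every admissible sequence of points $z$, we have $\PP(|\mathsf N(z)-2J|>2)\to0$ uniformly for $\sqrt{LT}\le z\le L-\sqrt{LT}$. Consequently
\[
\limsup\E\Bigl|\frac{\mathsf N}L-\frac2\lambda\Bigr|\le\frac2{J\lambda},
\]
and we let $J\to\infty$. The major clusters are counted in the same way, because $w\lambda<1<(1-w)\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Let $k':=2\pi j_*/L$, which tends to $k$ as $L\to\infty$. Section~\ref{sect:peaks}, Lemma~\ref{lem:gap} and Appendix~\ref{sect:appendix} use the value of $k$ only through finitely many strict inequalities. For $L\ge L_0$ they therefore hold with $k'$ and $\sigma(k')$ in place of $k$ and $\sigma_*$, and with some $w\in(0,w_c)$ depending on $L$. Lemma~\ref{lem:approx} holds on $\T_L$ with $\sigma(k')$, since this is the maximum of $\sigma$ over the available frequencies.

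We repeat the proof of Proposition~\ref{prop:select} with $\ell=\ell'=L$, so that no localization is needed, and we define $t_1$ by $n^{-1/2}e^{\sigma(k')t_1}=a$. All frequencies other than $\pm k'$ now have a uniformly smaller growth rate. Hence \eqref{envelope} holds with the constant amplitude $A=Z_{t_1}(k')/L$, and \eqref{L2} holds for $r=0$. The rest of that proof is unchanged. Finally, the proof of Proposition~\ref{prop:freeze} applies with the gaps indexed modulo $2j_*$. It shows that all of them become empty, which leaves exactly $2j_*$ clusters with the stated properties.
\end{proof}

\appendix
\section{Proof of the existence of the periodic solution}\label{sect:appendix}

We prove Lemma~\ref{lem:entry} by means of an invariant region for the Fourier coefficients. Let $S(x):=\sinc(kx)$. Rounded to five decimals,
\[
\begin{array}{c|rrrrrr}
x&\frac12&\frac32&\frac52&\frac72&\frac92&\frac{11}2\\ \hline
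S&0.70566&-0.20656&0.09163&-0.03440&-0.00065&0.02289
\end{array}
\]
\[
\begin{array}{c|rrrrr}
x&1&2&3&4&5\\ \hline
S(x)&0.12317&-0.11566&0.10377&-0.08833&0.07046\\
S(x+5)&-0.05139&0.03240&-0.01471&-0.00065&0.01287
\end{array}
\]
Since $|S(\frac{13}2)|<0.04$ and $|S(x)|\le1/(kx)$, we also have
\begin{equation}\label{Stail}
|S(x)|\le0.052\qquad\text{for }x\in\tfrac12\N,\quad x\ge\tfrac72,\quad x\ne4,5 .
\end{equation}
All the inequalities below hold with margins larger than the rounding errors.

\begin{proof}[Proof of Lemma~\ref{lem:entry}]
We write $F=\sum_jF_je^{ijkx}$ with $F_0=1$ and $F_{-j}=F_j\in\R$. By \eqref{fourier},
\[
F_j'=\sum_{a+b=j}c(a,b)F_aF_b,\qquad c(a,b):=2S(\tfrac{a-b}2)-S(a)-S(b).
\]
Set $r:=F_1>0$, $s:=r^2$, $\gamma:=r'/r$, and $F_j=u_jr^j$ for $j\ge1$. Then $u_1=1$, $\gamma=\sigma_*+R_1$, and
\begin{equation}\label{uj}
u_j'=G_j+R_j-\bigl(j\gamma-\sigma(jk)\bigr)u_j\qquad(j\ge2),
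\end{equation}
where
\[
G_j:=\sum_{a=1}^{j-1}c(a,j-a)u_au_{j-a},\qquad R_j:=2\sum_{a\ge1}c(-a,j+a)s^au_au_{j+a}.
\]
We claim that for $0<s\le0.38$ the vector field \eqref{uj} points strictly inwards on every face of the region
\begin{equation}\label{box}
\begin{gathered}
0.7\le u_2\le0.92,\qquad0.4\le u_3\le0.7,\qquad0\le u_4\le0.57,\\
0\le u_5\le0.65,\qquad|u_j|\le0.65\quad(j\ge6).
\end{gathered}
\end{equation}

\step{Step 1: the first two modes.} We evaluate the terms with $a\le3$ in $R_1$ and $R_2$. For $a\ge4$ we use $|c(-a,a+1)|\le0.263$ and $|c(-a,a+2)|\le0.282$. With coefficients rounded to four decimals, this gives in the region \eqref{box}
\begin{align*}
\gamma&=\sigma_*-0.8412\,su_2+0.3903\,s^2u_2u_3+E_1,\\
u_2'&=1.7537-(1.2760+2\gamma)u_2-0.9165\,su_3+0.8231\,s^2u_2u_4+E_2,
\end{align*}
where $|E_1|\le0.21s^3$ and $|E_2|\le(0.46u_3+0.15)s^3$. In particular
\begin{equation}\label{gamma}
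0.29\le\gamma\le\sigma_* .
\end{equation}
We substitute the first formula into the second. The worst case is $u_3=0.4$, $u_4=0.57$ on the upper face, and $u_3=0.7$, $u_4=0$ on the lower face. We obtain
\begin{align*}
u_2'&\le-0.480+1.058s+0.168s^2+0.721s^3<-0.01&&\text{if }u_2=0.92,\\
u_2'&\ge0.053+0.182s-0.268s^2-0.77s^3>0.04&&\text{if }u_2=0.7 .
\end{align*}

\step{Step 2: the modes $3\le j\le10$.} For $j\ge3$ and $a\ge3$ we have $|c(-a,j+a)|\le0.297$, so these terms contribute at most $0.023$ to $|R_j|$. Evaluating the terms with $a=1,2$ we get
\[
-0.03\le R_3\le0.1,\qquad|R_4|\le0.035,\qquad|R_5|\le0.11,\qquad|R_6|\le0.24 .
\]
For $j\ge7$ we have $|c(-a,j+a)|\le0.317$ for all $a\ge1$, and $\sum_as^a|u_a|\le0.572$. Hence again $|R_j|\le0.24$.

Estimating the finite sums $G_j$ term by term in the region \eqref{box} gives
\[
\begin{array}{c|rrrrrrrr}
j&3&4&5&6&7&8&9&10\\ \hline
-\sigma(jk)&3.034&2.286&1.774&1.482&2.202&2.324&2.001&1.744\\
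G_j\le&2.584&1.916&1.84&1.36&1.70&0.92&2.04&2.21\\
G_j\ge&1.965&1.10&0.28&-1.36&-1.70&-0.92&-2.04&-2.21
\end{array}
\]
Together with \eqref{gamma}, these bounds give the required sign in \eqref{uj} on each face. The three tightest cases are
\begin{align*}
u_3=0.4:&\qquad u_3'\ge1.935-0.4\,(3.034+3\sigma_*)>0.02,\\
u_3=0.7:&\qquad u_3'\le2.684-0.7\,(3.033+0.87)<-0.04,\\
u_4=0.57:&\qquad u_4'\le1.951-0.57\,(2.285+1.16)<-0.01 .
\end{align*}

\step{Step 3: the modes $j\ge11$.} Let $\bar u_1=1$, $\bar u_2=0.92$, $\bar u_3=0.7$, and $\bar u_a=0.65$ for $a\ge4$. Then
\[
\frac{|G_j|}{0.65}\le\sum_{a=1}^{j-1}\bigl(2|S(a-\tfrac j2)|+2|S(a)|\bigr)\bar u_{\min\{a,j-a\}} .
\]
We use $|S|\le0.052+(|S|-0.052)_+$. The constant part contributes $0.208\,(0.65j+0.69)$. By \eqref{Stail} the other part has finitely many terms, and it contributes at most $2.22$ through $S(a-\frac j2)$ and at most $0.49$ through $S(a)$. Moreover $-\sigma(jk)=2-4S(\frac j2)+2S(j)\ge1.688$. Therefore
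\[
\frac{|G_j|+|R_j|}{0.65}\le0.136j+3.23<0.29j+1.688\le j\gamma-\sigma(jk).
\]
This completes the proof of the claim.

\step{Step 4: construction of $F$.} We truncate the system by setting $F_j=0$ for $|j|>j_0$, with $j_0\ge6$. We start it in the region \eqref{box} with a small value of $r$. By the claim and \eqref{gamma}, the solution stays in this region until $s=0.38$, and we call that time $0$.

We now let $j_0\to\infty$ and let the initial value of $r$ tend to zero. By \eqref{gamma} the initial time tends to $-\infty$. The bound $|F_j|\le r^{|j|}$ allows us to pass to the limit along a subsequence. We obtain a smooth solution on $(-\infty,0]$ that satisfies \eqref{box} and \eqref{gamma}. Since $\gamma=\sigma_*+O(r^2)$, a translation in time gives \eqref{ancient}. Let $t_0$ be the time at which $s=0.38$ after this translation.

The solution is positive for very negative times. As long as it is nonnegative, \eqref{kinetic} gives $-\lambda F\le\partial_tF\le2\lambda\|F\|_\infty$. Hence it stays positive and extends to all times. It also stays smooth, since each derivative in $x$ solves a linear equation whose coefficients involve only lower derivatives.

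\step{Step 5: the variance at time $t_0$.} With $x_*=\sqrt{5/6}$ we have
\[
V=\frac56-\frac{2x_*^3}{3p}+\sum_{j\ge1}v_jF_j,\qquad v_j=\frac4{\pi kj^2}\Bigl(x_*\cos(jkx_*)-\frac{\sin(jkx_*)}{jk}\Bigr).
\]
The constant term is less than $0.3829$. Moreover
\[
v_1<-0.4366,\quad0<v_2<0.0579,\quad0<v_3<0.004,\quad v_4<0,\quad|v_j|<0.018\ \ (j\ge5).
\]
For $r=\sqrt{0.38}$, the bounds \eqref{box} give
\[
V(t_0)\le0.3829-0.2691+0.0203+0.0007+0.0028=0.1376<\tfrac5{36}.\qedhere
\]
\end{proof}

\end{document}
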